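\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}{Problem}
\renewcommand{\theproblem}{\Alph{problem}}
\newcommand{\R}{\mathbb R}
\newcommand{\dr}{\mathrm d}
\newcommand{\er}{\mathrm e}
\newcommand{\ir}{\mathrm i}
\newcommand{\pO}{\partial\Omega}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\Re}{\operatorname{Re}}
\title{The third heat invariant and optimal Weyl remainders\\ for convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
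\maketitle

\begin{abstract}
We show that the Dirichlet and Neumann heat traces of every bounded convex domain in $\R^d$ admit a three-term expansion, and we compute the third coefficient. No regularity of the boundary is assumed. In the plane this extends Kac's formula to all convex drums, and shows that among them the presence of a corner can be heard. We also bound the remainder after two terms, uniformly over convex domains and with the optimal order, for the heat trace and for Riesz means of order greater than three. For all other positive orders we improve the bounds of Frank and Larson.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}
\subsection{Statement of the problems}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded convex domain with inradius $r$, and let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of its Neumann or Dirichlet Laplacian. We treat both problems at once: \emph{upper signs refer to the Neumann problem and lower signs to the Dirichlet problem}. For $\Re t>0$ put
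\[
Z(t):=\sum_k\er^{-t\lambda_k},\qquad
E(t):=Z(t)-(4\pi t)^{-d/2}\Big(|\Omega|\pm\frac{\sqrt{\pi t}}2\,|\pO|\Big).
\]
Brown \cite{Brown} proved that $E(t)=o(t^{(1-d)/2})$ as $t\to0^+$ for all Lipschitz domains. The next term of the expansion is determined by the limit
\begin{equation}\label{eq:a}
a(\Omega):=\lim_{t\to0^+}t^{-1}(4\pi t)^{d/2}E(t),
\end{equation}
provided that it exists.

This coefficient is the subject of the last part of Kac's paper \cite{Kac}. He studied it for convex polygons and predicted its value for smooth drums by polygonal approximation. For a smooth boundary, McKean and Singer \cite{MS} proved that
\begin{equation}\label{eq:MS}
a(\Omega)=\frac13\int_{\pO}\mathcal H\,\dr S,
\end{equation}
where $\mathcal H$ is the sum of the principal curvatures. Polygons and polyhedra were studied by Fedosov \cite{Fedosov}, see also \cite{vdBS} for polygons. If $d=2$ and the boundary is smooth apart from finitely many corners with angles $\theta_j$, near which it consists of straight segments, then for both boundary conditions
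\begin{equation}\label{eq:NRS}
a(\Omega)=\frac13\int_{\pO\setminus\{\text{corners}\}}\mathcal H\,\dr S+\sum_j\frac{\pi^2-\theta_j^2}{6\theta_j};
\end{equation}
see \cite{NRS}, which also treats curved corners.

A general convex domain lies far outside these classes. Its edges may be dense in the boundary, and its curvature may be a singular continuous measure. It cannot be reached by approximation either, since $a(\Omega)$ jumps when a corner is rounded off \cite{MR}. To our knowledge, the following question has remained open even in the plane.

\begin{problem}\label{pr:A}
Does the limit \eqref{eq:a} exist for every bounded convex domain? If so, what is its value?
\end{problem}

The second problem concerns bounds which are uniform in $\Omega$. For $\gamma>0$ and $\lambda\ge0$ let
\[
R_\gamma(\lambda):=\sum_k(\lambda-\lambda_k)_+^\gamma-L_{\gamma,d}|\Omega|\lambda^{\gamma+\frac d2}\mp\frac14L_{\gamma,d-1}|\pO|\lambda^{\gamma+\frac{d-1}2},
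\quad L_{\gamma,n}:=\frac{\Gamma(\gamma+1)}{(4\pi)^{n/2}\Gamma(\gamma+1+\frac n2)}.
\]
Extending \cite{FL20}, Frank and Larson \cite[Theorem 1.2]{FL25} proved that for all convex $\Omega$ and all $\lambda>0$,
\begin{equation}\label{eq:FL}
\frac{|R_\gamma(\lambda)|}{|\pO|\lambda^{\gamma+\frac{d-1}2}}\le C
\begin{cases}
\big(1+\log_+(r\sqrt\lambda)\big)^{-\delta\max\{1,\gamma\}}+(r\sqrt\lambda)^{1-d}&\text{(Neumann)},\\
(r\sqrt\lambda)^{-\delta/11}&\text{(Dirichlet)}.
\end{cases}
\end{equation}
Here $\delta=1$ if $\gamma\ge1$, $\delta\in(0,\gamma)$ is arbitrary otherwise, and $C=C(d,\gamma,\delta)$. They point out that these error terms are probably not of optimal order. For related uniform bounds see \cite{FLheat} (Neumann heat trace), \cite{vdB} (Dirichlet heat trace, under a curvature bound) and \cite{JL} (counting function).

\begin{problem}\label{pr:B}
Find the optimal order of the uniform bounds on $E(t)$ and $R_\gamma(\lambda)$ for convex domains.
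\end{problem}

\subsection{Statements of the main results}

Let $\kappa$ be the \emph{mean curvature measure} of $\Omega$. It is defined by the local Steiner formula \cite[\S4.2]{Schneider}: for a Borel set $F\subset\pO$, the exterior points within distance $s$ of $\Omega$ whose nearest boundary point lies in $F$ occupy the volume $s|F|+\frac{s^2}2\kappa(F)+O(s^3)$. For a smooth boundary, $\dr\kappa=\mathcal H\,\dr S$.

We call $p\in\pO$ \emph{regular} if the tangent cone at $p$ is a half-space, and then set $\theta(p):=\pi$. We call $p$ an \emph{edge point} if the tangent cone is congruent to $S_\theta\times\R^{d-2}$, where $S_\theta$ is a planar sector of angle $\theta\in(0,\pi)$, and then set $\theta(p):=\theta$. The remaining points form a $\kappa$-null set, see \S\ref{sec:kappa}. Our first result solves Problem \ref{pr:A}.

\begin{theorem}\label{thm:third}
For every bounded convex domain $\Omega\subset\R^d$ and both boundary conditions, the limit \eqref{eq:a} exists, and
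\begin{equation}\label{eq:third}
a(\Omega)=\int_{\pO}\frac{\pi+\theta(p)}{6\,\theta(p)}\,\dr\kappa(p).
\end{equation}
\end{theorem}

In the plane, $\kappa$ has total mass $2\pi$ and an atom of mass $\pi-\theta$ at each corner of angle $\theta$. This gives the following statement.

\begin{corollary}\label{cor:plane}
Let $\Omega\subset\R^2$ be a bounded convex domain, and let $\theta_j$ be the angles of its finitely or countably many corners. Then, as $t\to0^+$,
\[
Z(t)=\frac{|\Omega|}{4\pi t}\pm\frac{|\pO|}{8\sqrt{\pi t}}+\frac16+\sum_j\frac{(\pi-\theta_j)^2}{24\pi\theta_j}+o(1).
\]
In particular, either spectrum determines whether a convex planar domain has $C^1$ boundary.
\end{corollary}

For piecewise smooth domains the audibility of corners is due to Lu and Rowlett \cite{LR}, see also \cite{NRS}.

We turn to Problem \ref{pr:B}. In view of the application to Riesz means, we allow complex times.

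\begin{theorem}\label{thm:heat}
There is a constant $C=C(d)$ such that for every bounded convex domain, both boundary conditions, and all $t$ with $0<\tau:=\Re t\le r^2$,
\[
|E(t)|\le C\,\frac{|\pO|}{r}\,\tau^{1-\frac d2}\Big(\frac{|t|}{\tau}\Big)^3 .
\]
\end{theorem}

\begin{theorem}\label{thm:riesz}
Let $\eta=1$ if $\gamma>3$, and let $\eta\in(0,\gamma/3)$ be arbitrary if $0<\gamma\le3$. There is a constant $C=C(d,\gamma,\eta)$ such that for every bounded convex domain, both boundary conditions, and all $\lambda\ge r^{-2}$,
\begin{equation}\label{eq:riesz}
|R_\gamma(\lambda)|\le C\,|\pO|\,\lambda^{\gamma+\frac{d-1}2}\,(r\sqrt\lambda)^{-\eta}.
\end{equation}
Moreover, for $\gamma>3$,
\begin{equation}\label{eq:riesz3}
R_\gamma(\lambda)=\Big(\frac{a(\Omega)}{4\pi}L_{\gamma,d-2}+o(1)\Big)\lambda^{\gamma+\frac{d-2}2}\qquad\text{as }\lambda\to+\infty.
\end{equation}
\end{theorem}

\begin{remark}
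By \eqref{eq:third}, $a(\Omega)\ge\frac13\kappa(\pO)>0$. Hence neither the power of $t$ in Theorem \ref{thm:heat} (for real $t$) nor the exponent $\eta=1$ in \eqref{eq:riesz} can be improved, for any convex domain. This settles Problem \ref{pr:B} for the heat trace and for $\gamma>3$. For $\gamma\le3$ we do \emph{not} claim that \eqref{eq:riesz} is optimal. It does improve the order in \eqref{eq:FL} for every $\gamma>0$, and in the Neumann case it replaces a logarithm by a power.
\end{remark}

\subsection{Organisation of the paper}

In \S\ref{sec:prel} we collect facts about the distance function, the measure $\kappa$, and heat kernels. In \S\ref{sec:main} we derive an exact formula for the heat kernel on the diagonal, and deduce Theorem \ref{thm:heat} and the bound \eqref{eq:riesz}. The formula comes from the substitution $V=\er^{-\alpha\rho}U$, with $\rho$ the distance to the boundary, which Grebenkov, Levitin, Perfekt and Polterovich \cite{GLPP} used to compare Dirichlet-to-Neumann maps. Theorem \ref{thm:third} and the asymptotics \eqref{eq:riesz3} are proved in \S\ref{sec:third}. Examples and further questions are discussed in \S\ref{sec:ex}.

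\section{Preliminaries}\label{sec:prel}

Unless stated otherwise, the positive constants $C,c$ depend only on $d$. We write $B(x,R)$ for an open ball and $B_R:=B(0,R)$. We shall often use that $|\pO\cap B(x,R)|\le CR^{d-1}$, by convexity.

\subsection{The distance function}

Let $\rho:=\dist(\cdot,\pO)$ in $\overline\Omega$. Its extension $b$, equal to $-\dist(\cdot,\Omega)$ outside $\Omega$, is concave on $\R^d$, and $|\nabla b|=1$ almost everywhere. Thus
\[
\mu:=-\Delta b
\]
is a non-negative measure. At regular boundary points we set $\nabla\rho:=-n$, where $n$ is the outward unit normal; this is a supergradient of $b$. We have the Green formula
\begin{equation}\label{eq:green}
\int_\Omega\varphi\,\dr\mu=\int_\Omega\nabla\varphi\cdot\nabla\rho\,\dr x+\int_{\pO}\varphi\,\dr S .
\end{equation}
It is proved for Lipschitz $\varphi$ in \cite[\S3.3]{GLPP}, and extends to $\varphi\in H^1(\Omega)\cap C(\overline\Omega)$ by approximation. For $\varphi=\psi_t(\rho)$, where $\psi_t(s):=\int_s^\infty\er^{-\sigma^2/t}\dr\sigma$ and $\Re t>0$, it gives
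\begin{equation}\label{eq:layer}
\int_\Omega\er^{-\rho^2/t}\,\dr x=\frac{\sqrt{\pi t}}2|\pO|-\int_\Omega\psi_t(\rho)\,\dr\mu .
\end{equation}

We measure the failure of $\rho$ to be affine by the non-negative quantities
\[
D(x,y):=\rho(x)+\nabla\rho(x)\cdot(y-x)-\rho(y),\qquad \beta(y,R):=R^{1-d}\mu(B(y,R)).
\]
They are related by a standard property of convex functions.

\begin{lemma}\label{lem:convex}
Let $u$ be convex in $B_{2R}\subset\R^n$, and let $\partial u$ be its subdifferential. Then $\beta_u(s):=s^{1-n}(\Delta u)(B_s)$ is non-decreasing, and
\[
c\,\beta_u(R)\le\osc_{B_R}\partial u\le C\beta_u(2R),
\]
with constants depending only on $n$.
\end{lemma}

\begin{proof}
Subtracting an affine function, assume that $u\ge0=u(0)$. The mean $m(s)$ of $u$ over $\partial B_s$ is convex in $s$, and its left derivative is a constant multiple of $\beta_u(s)$. This gives the monotonicity and the first inequality. It also gives $m(s)\le CR\beta_u(2R)$ for $s<2R$. By subharmonicity $u\le CR\beta_u(2R)$ in $B_{3R/2}$, and the second inequality follows by convexity.
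\end{proof}

In particular, $\beta(y,R)$ is non-decreasing in $R$, $\beta\le C$, and
\begin{equation}\label{eq:D}
D(x,y)\le C|x-y|\,\beta(z,3|x-y|)\qquad\text{for both }z=x\text{ and }z=y.
\end{equation}

For $T>0$ let $\Omega_T:=\{b>T\}$, and for $T<r$ let
\[
X_T:=\{y\in\Omega:\dist(y,\Omega_T)>3T\}.
\]
This is the part of $\Omega$ which is thin at the scale $T$.

\begin{lemma}\label{lem:layer}
We have $|\Omega|\le r|\pO|$, and
\[
\int_{\R^d}\er^{-|b|/T}\dr\mu\le C\,T\,\frac{|\pO|}r\quad(0<T\le4r),\qquad
|X_T+B_T|\le C\,T^2\,\frac{|\pO|}r\quad(0<T<r).
\]
\end{lemma}

\begin{proof}
Let $P(s)$ be the perimeter of $\{b>s\}$, with $P(s)=0$ for $s\ge r$. Place the origin at the centre of an inscribed ball. Then $\{b>s\}\supset(1-s/r)\Omega$ for $0\le s<r$, and $\{b>-s\}\subset(1+s/r)\Omega$ for $s\ge0$. Perimeter is monotone on convex sets, so $P$ is non-increasing and, as in \cite{Larson},
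\begin{equation}\label{eq:P}
P(s)\ge(1-s/r)_+^{d-1}|\pO|,\qquad P(-s)\le(1+s/r)^{d-1}|\pO|\qquad(s\ge0).
\end{equation}
The coarea formula gives $|\Omega|=\int_0^rP\,\dr s\le r|\pO|$. It also gives $\int\psi(b)\,\dr\mu=\int\psi'(s)P(s)\,\dr s$ for $\psi\in C_c^1(\R)$, so that the image of $\mu$ under $b$ is $-\dr P$. The bound on the integral now follows from \eqref{eq:P}.

The set $X_T+B_T$ lies in $\Omega+B_T$ and does not meet its subset $\Omega_T+B_{2T}$. Moreover,
\[
|\Omega+B_T|\le|\Omega|+TP(-T),\qquad |\Omega_T+B_{2T}|\ge|\Omega|-T|\pO|+2TP(T),
\]
the latter by Steiner's formula. Subtracting and using \eqref{eq:P} completes the proof.
\end{proof}

\subsection{The mean curvature measure}\label{sec:kappa}

The measure $\kappa$ is determined locally, and is weakly continuous under Hausdorff convergence of convex bodies \cite[\S4.2]{Schneider}. Suppose that $\Omega$ is locally given by $x_d>f(x')$, with $f$ convex and $|\nabla f|\le L$. Then, after projection to $\R^{d-1}$,
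\begin{equation}\label{eq:graph}
(1+L^2)^{-1}\Delta f\le\kappa\le\Delta f .
\end{equation}
For smooth $f$ this follows from $\mathcal H\,\dr S=\big(\Delta f-\frac{\nabla^2f[\nabla f,\nabla f]}{1+|\nabla f|^2}\big)\dr x'$, and in general by mollification.

By \eqref{eq:graph} and Lemma \ref{lem:convex}, $\kappa(B(y,R))\le C_\Omega R^{d-2}$. For $d\ge3$, the points which are neither regular nor edge points have $\sigma$-finite $(d-3)$-dimensional measure \cite[Theorem 2.2.5]{Schneider}, and hence form a $\kappa$-null set. For $d=2$ there are no such points.

By a \emph{dilate} of $\Omega$ we mean a domain $\Omega^\ell:=(\Omega-p)/\ell$ with $p\in\pO$ and $0<\ell\le1$.

\begin{lemma}\label{lem:kappa}
There is a constant $C_\Omega$ such that, in every dilate of $\Omega$,
\[
\beta(y,R)\le C_\Omega\,\kappa(B(y,C_\Omega R))\qquad\text{whenever }R\ge1+|b(y)|.
\]
\end{lemma}

\begin{proof}
Consider first $\Omega$ itself, and let $|b(y)|\le R\le R_0$. Here $R_0$ is so small that the relevant part of $\pO$ lies in one of finitely many graph charts. For almost every $z\in B(y,R)$, the vector $-\nabla b(z)$ is an outward unit normal at some point of $\pO\cap B(y,3R)$. Apply Lemma \ref{lem:convex} to $-b$ and then to $f$, and use \eqref{eq:graph}. This gives
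\[
\beta(y,R)\le C_\Omega R^{2-d}\kappa(B(y,C_\Omega R)).
\]
The inequality is scale invariant, so it proves the claim in $\Omega^\ell$ if $\ell R\le R_0$. If $\ell R>R_0$, then $B(y,C_\Omega R)$ contains the whole boundary of $\Omega^\ell$. Its $\kappa$-measure is then at least $\kappa(\pO)>0$, while $\beta\le C$.
\end{proof}

\subsection{Heat kernels}

Let $p_t(x,y)$ be the Neumann or Dirichlet heat kernel. It is continuous up to the boundary, and $\int_\Omega p_t(x,y)\,\dr y\le1$ for $t>0$. The Li--Yau bound \cite{LY} for convex domains (see also \cite{FLheat}) states that
\begin{equation}\label{eq:LY}
0\le p_t(x,y)\le\frac{C\,\er^{-c|x-y|^2/t}}{|B(x,\sqrt t)\cap\Omega|},\qquad t>0 .
\end{equation}
It holds for both kernels, since the Dirichlet one is the smaller. For $\tau=\Re t>0$, the eigenfunction expansion gives
\begin{equation}\label{eq:complex}
|p_t(x,y)|^2\le p_\tau(x,x)\,p_\tau(y,y),\qquad\|p_t(x,\cdot)\|^2_{L^2(\Omega)}=p_{2\tau}(x,x).
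\end{equation}

Let $F\subset\Omega$ be measurable, and cover it by balls of radius $\sqrt\tau/2$ centred at a maximal $\sqrt\tau/2$-separated subset. By \eqref{eq:LY}, each ball contributes at most $C$ to the integral of $p_\tau(y,y)$. Hence
\begin{equation}\label{eq:cover}
\int_Fp_\tau(y,y)\,\dr y\le C\tau^{-d/2}\,|F+B_{\sqrt\tau}| .
\end{equation}

Finally, as $\ell\to0$ the dilates $\Omega^\ell$ increase to the tangent cone at $p$. For each $t>0$, their heat kernels converge to that of the cone, locally uniformly up to the boundary. Indeed, the semigroups converge strongly, by the standard monotone convergence argument for an exhaustion by subdomains. The kernels are bounded by \eqref{eq:LY}, and equicontinuous by the De Giorgi--Nash estimates, since the dilates are uniformly Lipschitz.

\section{Proofs of the uniform bounds}\label{sec:main}
\subsection{The main idea}

The observation behind \cite{GLPP} is that multiplication by $\er^{-\alpha\rho}$ preserves boundary values, while the curvature enters the resulting identities only through the measure $\mu$. There $\alpha$ is a constant, and the term containing $\mu$ is discarded because of its sign. We apply the same substitution to the free heat kernel
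\[
U_t(x,y):=(4\pi t)^{-d/2}\er^{-|x-y|^2/4t},
\]
with an exponent depending on the pole and on time, and we keep the error terms. Namely, let
\[
V_t(x,y):=\er^{-\alpha\rho(x)}U_t(x,y),\qquad\alpha:=\frac{\rho(y)}t .
\]
In a half-space $V_t$ is the mirror image of $U_t$, so that $p_t=U_t\pm V_t$. In a convex domain it is a substitute for the mirror image which needs neither a reflection nor boundary coordinates.

\begin{prop}\label{prop:main}
Let $y\in\Omega$ and $\tau=\Re t>0$. Let $\Gamma$ be the polygonal path with consecutive vertices $0$, $\tau/2$, $t-\tau/2$, $t$. Then
\begin{equation}\label{eq:main}
p_t(y,y)-(4\pi t)^{-d/2}\big(1\pm\er^{-\rho(y)^2/t}\big)=\int_\Gamma(I_1+I_2+I_3)\,\dr s,
\end{equation}
where, with $p_{t-s}$, $V_s$ and $D$ all evaluated at $(x,y)$,
\[
I_1:=\pm\frac{\rho(y)}s\int_\Omega p_{t-s}V_s\,\dr\mu(x),\quad
I_2:=\mp\frac{\rho(y)}{s^2}\int_\Omega p_{t-s}V_sD\,\dr x,\quad
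I_3:=\frac1s\int_{\pO}p_{t-s}V_sD\,\dr S(x).
\]
\end{prop}

We postpone the proof to \S\ref{sec:proofprop}. The point is that all three terms are \emph{linear} in the Hessian of $\rho$, which is a measure controlled by its trace.

\begin{remark}
Combining the method of images with Duhamel's formula is classical, see \cite{MS}. The factor $\er^{-\rho(x)\rho(y)/t}$ is the probability that a Brownian bridge crosses a hyperplane, and is familiar as an approximation near curved boundaries, see e.g.\ \cite{Gobet}. The distributional Laplacian of $\rho$ was used by Savo \cite{Savo} to study the heat content.
\end{remark}

Put $T_s:=|s|/\sqrt{\Re s}$. Since $\rho$ is $1$-Lipschitz, $|x-y|^2+4\rho(x)\rho(y)\ge(\rho(x)+\rho(y))^2$. Therefore
\begin{equation}\label{eq:V}
|V_s(x,y)|\le|s|^{-d/2}\exp\Big(-\frac{|x-y|^2+\rho(x)^2+\rho(y)^2}{8T_s^2}\Big).
\end{equation}

\subsection{Proofs of Theorem \ref{thm:heat} and of the bound (\ref{eq:riesz})}

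\begin{proof}[Proof of Theorem \ref{thm:heat}]
Write $A:=|t|/\tau$ and $T:=T_t=A\sqrt\tau$. Suppose first that $T\ge r$. By \eqref{eq:cover}, Lemma \ref{lem:layer} and $\sqrt\tau\le r$,
\[
|E(t)|\le C\tau^{-d/2}r|\pO|\le C\tau^{-d/2}T^2|\pO|/r,
\]
which suffices. From now on let $T<r$.

Denote the left-hand side of \eqref{eq:main} by $J(y)$. By \eqref{eq:layer},
\begin{equation}\label{eq:EJ}
E(t)=\int_\Omega J\,\dr y\mp(4\pi t)^{-d/2}\int_\Omega\psi_t(\rho)\,\dr\mu .
\end{equation}
Since $|\psi_t(\rho)|\le CT\er^{-\rho/T}$, Lemma \ref{lem:layer} bounds the last term by $C\tau^{-d/2}T^2|\pO|/r$. The same bound holds for $\int_{X_T}|J|\,\dr y$, by \eqref{eq:complex}, \eqref{eq:cover} and Lemma \ref{lem:layer}. It remains to integrate \eqref{eq:main} over $Y:=\Omega\setminus X_T$.

On $\Gamma$ we have $T_s\le2T$ and $T_s^2/|s|\le2A$. Set
\[
G_s(x,y):=|s|^{-d/2}\er^{-|x-y|^2/16T_s^2}.
\]
We claim that
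\begin{equation}\label{eq:claim}
\int_Y|p_{t-s}(x,y)|\,G_s(x,y)\,\dr y\le C\tau^{-d/2},\qquad x\in\overline\Omega,\ s\in\Gamma .
\end{equation}
For $y\in Y$, the set $\Omega\cap B(y,5T)$ contains a ball of radius $T$. By convexity, $R^{-d}|B(x,R)\cap\Omega|$ is non-increasing in $R$. Hence \eqref{eq:LY} gives
\begin{equation}\label{eq:diag}
p_{\tau'}(x,x)\le C\tau^{-d/2}(1+|x-y|/T)^d,\qquad \tau/2\le\tau'\le\tau,\ x\in\overline\Omega,\ y\in Y .
\end{equation}
We treat the three segments of $\Gamma$ in turn. On the first one $s$ is real, and \eqref{eq:claim} follows from \eqref{eq:diag} and the first relation in \eqref{eq:complex}. On the second one $\Re s=\Re(t-s)=\tau/2$. By the Cauchy--Schwarz inequality, \eqref{eq:complex} and \eqref{eq:diag}, the square of the integral in \eqref{eq:claim} is at most
\[
C\tau^{-d/2}\int_{\R^d}G_s^2\,(1+|x-y|/T)^d\,\dr y\le C\tau^{-d/2}|s|^{-d}T_s^d\le C\tau^{-d}.
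\]
On the third segment $t-s$ is real and $G_s\le C\tau^{-d/2}$, so it suffices to recall that $\int p_{t-s}\,\dr y\le1$. This proves \eqref{eq:claim}.

Now let $m_s(x):=\int_{\R^d}\er^{-|z-x|/T_s}\dr\mu(z)$. By \eqref{eq:D}, with $R:=3|x-y|+T_s$,
\[
D(x,y)\le CR^{2-d}\mu(B(x,R))\le CT_s^{2-d}\er^{3|x-y|/T_s}m_s(x).
\]
Also, $|b(z)|\le\rho(x)+|z-x|$, so Fubini's theorem and Lemma \ref{lem:layer} give
\[
\int_\Omega\er^{-\rho/T_s}m_s\,\dr x\le CT_s^{d+1}\frac{|\pO|}r,\qquad
\int_{\pO}m_s\,\dr S\le CT_s^{d}\frac{|\pO|}r .
\]
By \eqref{eq:V}, each of $|V_s|$ and $T_s^{-1}\rho(y)|V_s|$, even when multiplied by $\er^{3|x-y|/T_s}$, is at most $CG_s\er^{-\rho(x)/T_s}$. Integrating first in $y$ by means of \eqref{eq:claim}, and then in $x$, we obtain
\[
\int_Y(|I_1|+|I_3|)\,\dr y\le C\tau^{-d/2}\frac{T_s^2}{|s|}\frac{|\pO|}r,\qquad
\int_Y|I_2|\,\dr y\le C\tau^{-d/2}\frac{T_s^4}{|s|^2}\frac{|\pO|}r .
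\]
Both expressions are at most $C\tau^{-d/2}A^2|\pO|/r$, and the length of $\Gamma$ is at most $2A\tau$. The theorem follows.
\end{proof}

\begin{proof}[Proof of \eqref{eq:riesz}]
The Laplace transform of $R_\gamma$ is $\Gamma(\gamma+1)t^{-\gamma-1}E(t)$. Hence
\begin{equation}\label{eq:inv}
R_\gamma(\lambda')=\frac{\Gamma(\gamma+1)}{2\pi\ir}\int_{\Re t=1/\lambda}\er^{t\lambda'}t^{-\gamma-1}E(t)\,\dr t .
\end{equation}
For $\gamma>3$ and $\lambda\ge r^{-2}$, Theorem \ref{thm:heat} now gives
\begin{equation}\label{eq:high}
\sup_{[0,\lambda]}|R_\gamma|\le C_\gamma|\pO|\lambda^{\gamma+\frac{d-1}2}(r\sqrt\lambda)^{-1}.
\end{equation}

For $\gamma\le3$ we interpolate, following \cite{FL25}. Let $0<\gamma_0<\gamma\le3<\gamma_1$. Up to constant factors, $R_\gamma$ and $R_{\gamma_1}$ are the Riemann--Liouville integrals of $R_{\gamma_0}$ of orders $\gamma-\gamma_0$ and $\gamma_1-\gamma_0$. Riesz's convexity theorem (see \cite[Part 2]{FL25}) states that in this situation
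\[
\sup_{[0,\lambda]}|R_\gamma|\le C_{\gamma_0,\gamma,\gamma_1}\Big(\sup_{[0,\lambda]}|R_{\gamma_0}|\Big)^{1-\eta}\Big(\sup_{[0,\lambda]}|R_{\gamma_1}|\Big)^{\eta},\qquad\eta=\frac{\gamma-\gamma_0}{\gamma_1-\gamma_0}.
\]
By \eqref{eq:FL}, $\sup_{[0,\lambda]}|R_{\gamma_0}|\le C_{\gamma_0}|\pO|\lambda^{\gamma_0+\frac{d-1}2}$ for $\lambda\ge r^{-2}$. We bound the second factor by \eqref{eq:high}, and take $\gamma_0$ close to $0$ and $\gamma_1$ close to $3$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}\label{sec:proofprop}

Fix $y$ and let $\alpha=\rho(y)/s$. As functions of $x$,
\[
\nabla U_s=\frac{y-x}{2s}U_s,\qquad
\nabla V_s=\er^{-\alpha\rho}\nabla U_s-\alpha V_s\nabla\rho,\qquad
\partial_sV_s=\er^{-\alpha\rho}\Delta U_s+\frac{\alpha\rho}sV_s .
\]
Let $\varphi\in H^1(\Omega)\cap C(\overline\Omega)$. Apply the divergence theorem to the Lipschitz field $\er^{-\alpha\rho}\nabla U_s$, and \eqref{eq:green} to $\varphi V_s$. Using $|\nabla\rho|=1$, we find
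\begin{multline*}
\int_\Omega(\varphi\,\partial_sV_s+\nabla\varphi\cdot\nabla V_s)\,\dr x
=\int_\Omega\varphi V_s\Big(\frac{\alpha\rho}s+\frac\alpha s\nabla\rho\cdot(y-x)-\alpha^2\Big)\dr x\\
-\alpha\int_\Omega\varphi V_s\,\dr\mu+\int_{\pO}\varphi\,(\partial_nU_s+\alpha U_s)\,\dr S .
\end{multline*}
The bracket in the first integral on the right equals $\alpha D/s$. On $\pO$ we have $V_s=U_s$ and $2\partial_nU_s+\alpha U_s=-U_sD/s$.

Put $q_s:=U_s\pm V_s$. In the Dirichlet case $q_s$ vanishes on $\pO$, so in both cases it belongs to the form domain. For continuous $\varphi$ in the form domain we have shown that
\[
\int_\Omega(\varphi\,\partial_sq_s+\nabla\varphi\cdot\nabla q_s)\,\dr x
=\pm\alpha\int_\Omega\varphi V_s\Big(\frac Ds\,\dr x-\dr\mu\Big)-\frac1s\int_{\pO}\varphi V_sD\,\dr S .
\]
In the Dirichlet case all boundary integrals vanish.

Take $\varphi=p_{t-s}(\cdot,y)$. The left-hand side becomes the derivative of $\Phi(s):=\int_\Omega p_{t-s}q_s\,\dr x$, and the right-hand side becomes $-(I_1+I_2+I_3)$. As $s\to0^+$, the kernel $U_s$ is an approximate identity and $V_s\to0$ uniformly by \eqref{eq:V}, so $\Phi(s)\to p_t(y,y)$. As $s\to t$ along $\Gamma$, we have $\Phi(s)\to q_t(y,y)$. The terms $I_j$ are integrable near $s=0$ by \eqref{eq:V}. Near $s=t$ they are $O(|t-s|^{-1/2})$, by \eqref{eq:LY} and $\beta\le C$. Integration along $\Gamma$ gives \eqref{eq:main}.\qed

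\section{The third term}\label{sec:third}

In this section $\Omega$ is fixed and constants may depend on it. For $t>0$, define a signed measure on $\Omega$ by
\[
\nu_t:=t^{-1}\Big(\big[(4\pi t)^{d/2}p_t(y,y)-1\mp\er^{-\rho(y)^2/t}\big]\dr y\mp\psi_t(\rho)\,\dr\mu\Big).
\]
By \eqref{eq:EJ}, $\nu_t(\Omega)=t^{-1}(4\pi t)^{d/2}E(t)$. We shall compare $\nu_t$ with $\kappa$ by blowing up at $\kappa$-almost every point.

Put $\ell:=\sqrt t\le1$. We mark objects belonging to the dilate $\Omega^\ell=(\Omega-p)/\ell$ by a superscript $\ell$, and write $\nu^\ell$ for its measure $\nu_1$. Under the dilation, $\nu_t$ and $\kappa$ become $\ell^{d-2}\nu^\ell$ and $\ell^{d-2}\kappa^\ell$.

\subsection{Domination by the curvature}

\begin{lemma}\label{lem:dom}
Uniformly over all dilates and all $x\in\R^d$,
\[
|\nu^\ell|(B(x,1))\le C\int\er^{-c|z-x|^2}\dr\kappa^\ell(z).
\]
\end{lemma}

\begin{proof}
We work in $\Omega^\ell$ with $t=1$, and omit the superscripts. Let $0<s<1$ and $\sigma:=s(1-s)$. The dilates satisfy a uniform interior cone condition, so \eqref{eq:LY} and \eqref{eq:V} give
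\begin{equation}\label{eq:product}
p_{1-s}(x,y)V_s(x,y)\le C\sigma^{-d/2}\er^{-c|x-y|^2/\sigma}\er^{-\rho(y)^2/8s}.
\end{equation}
Split the integrals $I_j$ into the shells $(k-1)\sqrt\sigma\le|x-y|<k\sqrt\sigma$, $k\ge1$. On the $k$th shell, \eqref{eq:D} and the monotonicity of $\beta$ give $D\le Ck\sqrt\sigma\,\beta(y,3k)$. The $\mu$-measure of this shell is at most $(k\sqrt\sigma)^{d-1}\beta(y,3k)$. Set $\bar\beta(y):=\sum_k\er^{-ck^2}\beta(y,3k)$, with a suitably small $c$. Since $\sigma\le s$, we get
\begin{equation}\label{eq:majorant}
|I_1|+|I_2|+|I_3|\le C\bar\beta(y)\Big(\frac{\rho(y)}{s\sqrt\sigma}+\frac1s\Big)\er^{-\rho(y)^2/8s}.
\end{equation}
The integral of the right-hand side over $0<s<1$ is at most
\[
C\bar\beta(y)\big(1+\log_+(1/\rho(y))\big)\er^{-\rho(y)^2/16}.
\]
Lemma \ref{lem:kappa}, applied with $R=3k+\rho(y)$, shows that
\[
\bar\beta(y)\er^{-\rho(y)^2/16}\le C\int\er^{-c|z-y|^2}\dr\kappa(z).
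\]
The logarithm has uniformly bounded integrals over unit balls. By Proposition \ref{prop:main}, this proves the bound for the first part of $\nu^\ell$. For the second part it follows directly from Lemma \ref{lem:kappa} and $\psi_1(\rho)\le C\er^{-\rho^2}$.
\end{proof}

Fix an even function $0\le\varphi\in C_c^\infty(B_1)$, and let $\chi(\xi):=c_d\er^{-|\xi|}$; both are normalised to have integral one. Write $\varphi_M:=M^{-d}\varphi(\cdot/M)$ and $\chi_M:=M^{-d}\chi(\cdot/M)$. For $M\ge1$,
\begin{equation}\label{eq:slow}
\varphi_M\le C\chi_M,\qquad|\varphi_M(\xi+\zeta)-\varphi_M(\xi)|\le CM^{-1}\er^{2|\zeta|}\chi_M(\xi).
\end{equation}
For a constant $w_0$ to be chosen below, define
\[
Q^\ell_p(\xi):=\frac{\big(\varphi_M*(\nu^\ell-w_0\kappa^\ell)\big)(\xi)}{(\chi_M*\kappa^\ell)(\xi)} .
\]
By Lemma \ref{lem:dom}, $|Q^\ell_p|\le C$. By scaling, $Q^\ell_p(\xi)$ is the value at $p+\ell\xi$ of the quotient of $\varphi_{M\ell}*(\nu_t-w_0\kappa)$ and $\chi_{M\ell}*\kappa$. Multiplying this quotient by its denominator and integrating over $\R^d$, we obtain
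\begin{equation}\label{eq:average}
\nu_t(\Omega)-w_0\kappa(\pO)=\int_{\pO}\Big(\int_{\R^d}\chi_M(\xi)\,Q^\ell_p(\xi)\,\dr\xi\Big)\dr\kappa(p).
\end{equation}

\subsection{Regular points and edge points}

At a regular point both $\nu^\ell$ and $\kappa^\ell$ tend to zero, at an unknown rate. The linearity of \eqref{eq:main} in the Hessian of $\rho$ allows us to compare them nevertheless.

\begin{lemma}\label{lem:regular}
There are constants $w_0$ and $C_0$, depending only on $d$ and the boundary condition, such that for every regular point $p$, every $\xi\in\R^d$ and every $M\ge1$,
\[
\limsup_{\ell\to0}|Q^\ell_p(\xi)|\le C_0/M .
\]
\end{lemma}

\begin{proof}
Choose coordinates $x=(x',x_d)$ in which the tangent cone is $H:=\{x_d>0\}$, and let $m_\ell:=(\chi_M*\kappa^\ell)(\xi)>0$. We have $\kappa^\ell\to0$ weakly and $\kappa^\ell(B_R)\le CR^{d-2}$, hence $m_\ell\to0$.

The function $u_\ell:=x_d-b^\ell$ is convex and non-negative, with $u_\ell(0)=0$. By Lemmas \ref{lem:convex} and \ref{lem:kappa}, for $R\ge1$,
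\begin{equation}\label{eq:growth}
\sup_{B_R}|\nabla u_\ell|\le C\beta^\ell(0,2R)\le C\kappa^\ell(B_{CR})\le C_{M,\xi}\,\er^{CR}\,m_\ell .
\end{equation}
Thus every sequence $\ell\to0$ has a subsequence along which $u_\ell/m_\ell$ converges locally uniformly to a convex function. It suffices to argue along such a subsequence. The equation $|\nabla b^\ell|=1$ reads $2\partial_du_\ell=|\nabla u_\ell|^2$, so the limit does not depend on $x_d$. Call it $f(x')$.

On any fixed ball, $\partial\Omega^\ell$ is eventually the graph of a convex function $f_\ell$, and $f_\ell(x')=u_\ell(x',f_\ell(x'))$. Hence $f_\ell/m_\ell\to f$, and $\nabla f_\ell\to0$ locally uniformly. Using also \eqref{eq:graph}, we obtain the weak limits
\[
\mu^\ell/m_\ell\to\Delta f\otimes\dr x_d,\qquad \kappa^\ell/m_\ell\to\Delta f\otimes\delta_0 .
\]
The first of these does not charge $\partial H$, so the convergence persists after restriction to $\Omega^\ell$ and $H$. Subgradients of convex functions converge at points where the limit is differentiable. Therefore, if $f$ is differentiable at $x'$ and $x_\ell\to x$, then
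\[
D^\ell(x_\ell,y)/m_\ell\to D_f(x',y'):=f(y')-f(x')-\nabla f(x')\cdot(y'-x').
\]
This applies to boundary points $x_\ell$ as well as to interior ones.

Let $\phi:=\varphi_M(\xi-\cdot)$. Express $\int\phi\,\dr\nu^\ell$ by means of Proposition \ref{prop:main}, and divide by $m_\ell$. We may pass to the limit first in the $x$-integrals, then in the $s$-integral, and then in the $y$-integral. The first step uses the convergence of heat kernels and the fact that the Gaussian decay in \eqref{eq:product} dominates the growth in \eqref{eq:growth}. The other two use the majorant \eqref{eq:majorant}. The limit $\mathcal L(\phi)$ is given by the same formula, with $\Omega^\ell$, $\rho$, $\mu$, $D$ replaced by $H$, $x_d$, $\Delta f\otimes\dr x_d$, $D_f$, and with the heat kernel of $H$.

Now substitute Taylor's formula
\[
D_f(x',x'+h)=\int_0^1(1-\vartheta)\,\nabla^2f(x'+\vartheta h)[h,h]\,\dr\vartheta .
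\]
After integration in $x'$ this is valid for the measure $\nabla^2f$, by mollification. All kernels occurring in $\mathcal L$ are invariant under horizontal translations. Hence Fubini's theorem gives
\[
\mathcal L(\phi)=\int_{\R^{d-1}}\operatorname{tr}\big(\mathsf A(z')\,\nabla^2f(\dr z')\big),\qquad
\mathsf A(z')=\int_{\R^d}\phi\big((z',0)+\zeta\big)\,\mathsf a(\dr\zeta).
\]
Here $\mathsf a$ is a measure with values in $(d-1)\times(d-1)$ matrices, which depends only on $d$ and the boundary condition. It has Gaussian tails: this follows from \eqref{eq:product} as in the proof of Lemma \ref{lem:dom}, with $|h|^2$ in place of $D$. The kernels are also invariant under $O(d-1)$, so $\mathsf a(\R^d)$ is a scalar matrix. We \emph{define} $w_0$ by $\mathsf a(\R^d)=w_0I$.

Since $f$ is convex, $|\nabla^2f|\le C\Delta f$. Therefore \eqref{eq:slow} yields
\[
\Big|\mathcal L(\phi)-w_0\int\phi(z',0)\,\Delta f(\dr z')\Big|\le\frac{C_0}M\int\chi_M\big(\xi-(z',0)\big)\,\Delta f(\dr z').
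\]
The left-hand side is the limit of $|Q^\ell_p(\xi)|$. The last integral is at most one, by the definition of $m_\ell$ and lower semicontinuity.
\end{proof}

\begin{lemma}\label{lem:edge}
There is a function $w$ on $(0,\pi)$, depending only on the boundary condition, such that for every edge point $p$ and every $M\ge1$,
\[
\lim_{\ell\to0}\int_{\R^d}\chi_M\,Q^\ell_p\,\dr\xi=w(\theta(p))-w_0 .
\]
\end{lemma}

\begin{proof}
The dilates increase to the wedge $S_\theta\times\R^{d-2}$. The heat kernels and the functions $b^\ell$ converge to those of the wedge, and so do $\mu^\ell$ and $\kappa^\ell$ in the weak sense. The limit of $\mu^\ell$ does not charge the boundary of the wedge. Write points as $(\zeta,x'')\in\R^2\times\R^{d-2}$. The heat kernel of the wedge is a product, so we have the weak limits
\[
\nu^\ell\to\nu^{S_\theta}\otimes\dr x'',\qquad\kappa^\ell\to(\pi-\theta)\,\delta_0\otimes\dr x'',
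\]
where $\nu^{S_\theta}$ is the measure $\nu_1$ of the planar sector. This measure is finite by Lemma \ref{lem:dom}.

Let $\bar\varphi_M$ and $\bar\chi_M$ be the integrals of $\varphi_M$ and $\chi_M$ over $x''$. Since $\kappa^\ell(B_R)\le CR^{d-2}$, the denominator of $Q^\ell_p$ also converges, and
\[
Q^\ell_p(\zeta,x'')\to\frac{(\bar\varphi_M*\nu^{S_\theta})(\zeta)-w_0(\pi-\theta)\bar\varphi_M(\zeta)}{(\pi-\theta)\,\bar\chi_M(\zeta)} .
\]
The convergence is bounded. Multiplying by $\chi_M$ and integrating proves the lemma with $w(\theta):=\nu^{S_\theta}(S_\theta)/(\pi-\theta)$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:third} and of the asymptotics (\ref{eq:riesz3})}

\begin{proof}[Proof of Theorem \ref{thm:third}]
Set $w(\pi):=w_0$. The functions $Q^\ell_p$ are uniformly bounded, and $\kappa$-almost every point is covered by Lemma \ref{lem:regular} or Lemma \ref{lem:edge}. Hence \eqref{eq:average} and Fatou's lemma give
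\[
\limsup_{t\to0^+}\Big|\nu_t(\Omega)-\int_{\pO}w(\theta(p))\,\dr\kappa(p)\Big|\le\frac{C_0}M\,\kappa(\pO).
\]
As $M$ is arbitrary, $a(\Omega)$ exists and equals $\int w(\theta)\,\dr\kappa$.

The function $w$ does not depend on $\Omega$, so it can be read off from special cases. Taking a ball in $\R^d$ and comparing with \eqref{eq:MS}, we get $w_0=\frac13$. Next take a convex planar domain which is smooth except for one corner of angle $\theta$ with straight sides. Comparing with \eqref{eq:NRS}, we get $(\pi-\theta)w(\theta)=(\pi^2-\theta^2)/6\theta$. Thus $w(\theta)=(\pi+\theta)/6\theta$ for all $\theta\in(0,\pi]$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:riesz3}]
By Theorem \ref{thm:heat}, the holomorphic functions $z\mapsto\lambda^{1-d/2}E(z/\lambda)$ are locally bounded in $\{\Re z>0\}$ as $\lambda\to+\infty$. By Theorem \ref{thm:third} they converge to $a(\Omega)z(4\pi z)^{-d/2}$ for $z>0$, and hence for $\Re z>0$ by Vitali's theorem. On the line $\Re z=1$ they are bounded by $C|z|^3$. For $\gamma>3$ we may therefore pass to the limit in \eqref{eq:inv}, with $\lambda'=\lambda$ and $t=z/\lambda$. This gives
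\[
\lambda^{-\gamma-\frac{d-2}2}R_\gamma(\lambda)\to\frac{a(\Omega)\,\Gamma(\gamma+1)}{(4\pi)^{d/2}\,\Gamma(\gamma+\frac d2)}=\frac{a(\Omega)}{4\pi}L_{\gamma,d-2},
\]
and completes the proof of Theorem \ref{thm:riesz}.
\end{proof}

\section{Examples and further questions}\label{sec:ex}
\subsection{Examples}

Let $\Omega$ be a convex planar domain whose tangent angle is a continuous singular function of arc length, such as a Cantor function. Its classical curvature vanishes almost everywhere, and it has no corners, so a formal use of \eqref{eq:NRS} would give zero. Corollary \ref{cor:plane} shows that the constant term of $Z(t)$ is $\frac16$, as for a disk.

For a circular cylinder of radius $R$ and height $h$ in $\R^3$, formula \eqref{eq:third} gives $a(\Omega)=\frac{2\pi h}3+\pi^2R$. This agrees with the product of the heat traces of a disk and an interval.

The factor $|\pO|/r$ in Theorem \ref{thm:heat} cannot be replaced by the total mean curvature. For an isosceles triangle with apex angle $\theta\to0$, both $a(\Omega)$ and $|\pO|/r$ are of order $1/\theta$, whereas $\kappa(\pO)=2\pi$.

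\subsection{Riesz means of low order}

The restriction $\gamma>3$ comes from the term $I_2$, which produces the factor $(|t|/\tau)^3$ in Theorem \ref{thm:heat}. For planar polygons, a three-term expansion of Riesz means is known for all $\gamma>1$ \cite{FL25}. It is natural to expect that \eqref{eq:riesz3}, and \eqref{eq:riesz} with $\eta=1$, hold for all convex domains in this range. We leave this question open.

\end{document}
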